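\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\E}{{\mathbb E}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\bP}{{\mathbf P}}
\newcommand{\bE}{{\mathbf E}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\ve}{\varepsilon}

\title{Averaging principle for the flows of\\ fully coupled rough slow-fast systems}
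\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hairer and Li proved that the solution flow of a slow-fast system driven by fractional Brownian motion converges to a Kunita flow, provided that the slow variable does not feed back into the fast one. They left the case of feedback open, even for Hurst parameter $H=1/2$. We settle it for non-degenerate systems on compact state spaces with at least two slow variables and $H\in(1/4,1)$. All finite-point motions converge, but the limit is a random map if and only if the second moment Lyapunov exponent of every frozen fast flow is non-positive. Otherwise, arbitrarily close particles driven by the same noise separate according to a Richardson law, whose exponent we identify. This always happens if the fast manifold is not simply connected. For one slow and one fast variable, the limit is coalescing.
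\end{abstract}

\section{Introduction}

In its classical form, a slow-fast system is a pair of stochastic differential equations (SDEs)
\[
\left\{
\begin{aligned}
dX^\ve_t&=f(X^\ve_t,Y^\ve_t)\,dt+\sigma(X^\ve_t,Y^\ve_t)\circ dB_t,\\
dY^\ve_t&=\ve^{-1}V_0(X^\ve_t,Y^\ve_t)\,dt+\ve^{-1/2}\textstyle\sum_{j}V_j(X^\ve_t,Y^\ve_t)\circ dw^j_t
\end{aligned}
\right.
\]
driven by independent Brownian motions (BMs). It is called fully coupled, or said to have feedback, if the $V_j$ depend on the slow variable. Holding that variable at $x$ and putting $\ve=1$ in the second equation gives the frozen flow $\phi^x_t$. By the averaging principle of Khas'minski\u{\i} \cite{khas}, $X^\ve$ converges in law to a diffusion whose coefficients are averages against the invariant measure of $\phi^x_t(y)$.

For rough differential equations (RDEs), the averaging principle was obtained in \cite{pix, ina2} when $B$ is a rough path (RP) of level 2, and by Inahama \cite{ina3} for level 3. See \cite{llpx} for a recent approach through rough SDEs. In these works the coefficient of the rough noise does not depend on the fast variable. The convergence is then strong, so it holds jointly for any finite set of initial points, and the limit is the flow of the averaged equation. Convergence in probability also holds for a general $\sigma(x,y)$ when $B$ is a fractional BM with $H>1/2$ \cite{hl1}.

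The situation changes when $\sigma$ depends on the fast variable and either $H\le 1/2$ or $\sigma$ averages to zero. The limit is no longer a function of $B$, and the joint behaviour of particles with different starting points becomes a separate question. Hairer and Li \cite{hl2} answered it for $H>1/3$ without feedback: after $\sigma$ is multiplied by $\ve^{1/2-H}$, the flow converges to that of a Kunita-type SDE. They remark in \cite[Section 1.2]{hl2} that this appears to be new even for $H=1/2$, and that it is unclear whether it extends to systems with feedback.

The purpose of this paper is to answer that question, including in the level 3 range. The answer is decided by the moment Lyapunov exponents
\begin{equation}\label{def.Lambda}
\Lambda_x(p)=\lim_{t\to\infty}\frac1t\log\E\bigl[|D\phi^x_t(y)v|^p\bigr],
\qquad
\xi(x)=\max\{p\ge0\mid\Lambda_x(p)\le0\}.
\end{equation}
Suppose that there are at least two slow variables. We prove that all finite-point motions converge, and that the limit is a random map exactly when $\Lambda_x(2)\le0$ for all $x$. Where $\Lambda_x(2)>0$, the limit sends a point to a non-atomic measure, and infinitely close particles reach distance $s$ in time $s^{2-\xi(x)+o(1)}$. This phenomenon is called spontaneous stochasticity. It is known from Kraichnan's model of turbulence \cite{bgk, ljr}, where a non-Lipschitz velocity field is prescribed. Here all coefficients are smooth, and the roughness is created by averaging.

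The mechanism is as follows. Take two slow particles at distance $\delta$. Even if the frozen flows synchronize, a burst of expansion separates the two fast variables by a distance of order one with probability about $\delta^{\xi}$. During a burst the slow particles receive different kicks. If $\xi<2$, their relative diffusivity is therefore $\delta^\xi$ instead of $\delta^2$.

Several ingredients come from earlier work. Lyapunov functions for two-point motions built from $\Lambda_x$ are due to Baxendale and Stroock \cite{bs}. Heavy tails for slightly different oscillators under common noise are known in physics \cite{gp}, and Freidlin and Koralov \cite{fk} use a similar exponent for perturbed degenerate diffusions. Section \ref{sec.SF} adapts the corrector method \cite{psv}, and comparison with a Bessel process is classical for Kraichnan's model. The main new step is a factorization of the relative diffusivity into a scalar and a smooth positive definite matrix (Proposition \ref{prop.D}). It holds also at $\xi=2$, and it comes from an index computation on the blow-up of the diagonal.

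Section \ref{sec.main} contains the assumptions, the results and examples. In Section \ref{sec.frozen} we study two frozen flows with nearby parameters. In Section \ref{sec.SF} we derive the limiting martingale problem from the RDE. The two parts are combined in Section \ref{sec.limit}, which ends with the proofs of the theorems.

\bigskip\noindent
{\bf Notation:}
We write $\T^m=\R^m/\mathbb Z^m$ and lift paths to $\R^m$ when convenient. The distance on $\T^m$ is $|x-x'|$, which is always abbreviated to $\delta$. The fast space $M$ is a compact connected Riemannian manifold without boundary, of dimension $n\ge1$. Its projectivized tangent bundle is $PM$, the diagonal of $M^2$ is $\Delta$, and $\cZ=\T^m\times M$. We write $\mu(g)=\int g\,d\mu$. Positive constants $c,C$ may change from line to line, and $a\asymp b$ means $cb\le a\le Cb$.

\section{Assumptions and main result}\label{sec.main}

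Let $B$ be a $d$-dimensional fractional BM with Hurst parameter $H\in(1/4,1)$, and let $w$ be an independent $e$-dimensional BM. Let $\Xi$ be the canonical geometric RP over $(B,w)$, that is, the limit of the lifts of the dyadic polygonal approximations \cite[Chapter 15]{fv}. For $H\le1/3$ it is the mixed RP of \cite[Section 4]{ina3}. We study the following RDE on $\cZ$ driven by $\Xi$:
\begin{equation}\label{def.SF}
\left\{
\begin{aligned}
dX^\ve_t&=f(X^\ve_t,Y^\ve_t)\,dt+\ve^{\frac12-H}\sigma(X^\ve_t,Y^\ve_t)\,dB_t,\\
dY^\ve_t&=\ve^{-1}V_0(X^\ve_t,Y^\ve_t)\,dt+\ve^{-\frac12}\textstyle\sum_{j=1}^eV_j(X^\ve_t,Y^\ve_t)\,dw^j_t.
\end{aligned}
\right.
\end{equation}
All coefficients are smooth, and $V^x_j=V_j(x,\cdot)$ is a vector field on $M$. The slow component started from $(x,y)$ is denoted by $X^\ve_t(x,y)$. The frozen flow $\phi^x_t$ solves $d\phi=V^x_0(\phi)dt+\sum_jV^x_j(\phi)\circ dw^j$, with the same $w$ for all $x$. The pair $(\phi^x_t,\phi^{x'}_t)$ is generated by the vector fields $V^{x,x'}_j=(V^x_j,V^{x'}_j)$ on $M^2$.

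\medskip\noindent
{\bf (H1)} Let $x\in\T^m$. The vectors $(V^x_j(y),V^x_j(y'))$, $1\le j\le e$, span $T_yM\oplus T_{y'}M$ if $y\ne y'$. The vectors $(V^x_j(y),\nabla_vV^x_j(y))$, $1\le j\le e$, span $T_yM\oplus T_yM$ if $0\neq v\in T_yM$.

\medskip\noindent
{\bf (H2)} For $x\ne x'$, the fields $V^{x,x'}_0,\dots,V^{x,x'}_e$ satisfy the parabolic H\"ormander condition on $M^2$. As $t\to\infty$, the law of $(\phi^x_t(y),\phi^{x'}_t(y'))$ converges weakly to a limit $\mu^{x,x'}$ which does not depend on $(y,y')$.

\medskip\noindent
{\bf (H3)} There are no $x\in\T^m$, $\ell\in\R^m\setminus\{0\}$ and smooth vector field $s$ on $M$ such that $\partial_\ell V^x_j=[V^x_j,s]$ for all $0\le j\le e$. Here $\partial_\ell$ is the derivative in $x$ along $\ell$.

\medskip\noindent
{\bf (H4)} For all $x\in\T^m$ and $\ell\in\R^m\setminus\{0\}$, the map $y\mapsto\ell^\top\sigma(x,y)$ is not constant.

\medskip
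Condition {\bf (H2)} holds if the pair is elliptic for $x\neq x'$. Condition {\bf (H3)} says that the feedback cannot be removed to first order by a change of the fast coordinate.

By {\bf (H1)}, $\phi^x_t(y)$ is elliptic and has a unique invariant law $\mu^x$. Put $\bar\sigma(x)=\mu^x(\sigma(x,\cdot))$. As in \cite{hl2} we also assume:

\medskip\noindent
{\bf (A)} If $H>1/2$, then $\bar\sigma\equiv0$.

\medskip
Let $P^x_t$ and $P^{x,x'}_t$ ($x\neq x'$) be the semigroups of $\phi^x$ and of the pair. By H\"ormander's theorem with parameters, $P^x_1$ and $P^{x,x'}_1$ have densities which are smooth in all variables, including $x$ and $x'$. They are thus compact Markov operators on continuous functions. Their only eigenvalue of modulus one is the simple eigenvalue $1$. Hence $\mu^x$ and $\mu^{x,x'}$ have densities which depend smoothly on the parameters, and the convergence to equilibrium is exponential, locally uniformly in the parameters.

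We next describe the limit. Fix $y\in M$ and set
\begin{equation}\label{def.Q}
Q(x,x')=\lim_{k\to\infty}\frac1k\,\E\Bigl[\int_0^k\sigma(x,\phi^x_t(y))\,dB_t\otimes\int_0^k\sigma(x',\phi^{x'}_t(y))\,dB_t\Bigr].
\end{equation}
We show in Section \ref{sec.SF} that this limit exists and does not depend on $y$. The kernel $Q$ is bounded, non-negative definite and smooth off the diagonal, and $Q(x,x)$ is smooth in $x$. A smooth drift $b$ is defined in \eqref{eq.bQ}. For $H=1/2$, $b(x)$ is the $\mu^x$-average of the It\^o drift of $X^\ve$, and $Q(x,x')=\int\sigma(x,y)\sigma(x',y')^\top d\mu^{x,x'}$ for $x\neq x'$. On $(\T^m)^l$ put
\[
\cA^{(l)}F=\sum_{i=1}^l\nabla_iF\langle b(x_i)\rangle+\frac12\sum_{i,j=1}^l\nabla_i\nabla_jF\langle Q(x_i,x_j)\rangle.
\]
Where the $x_i$ are distinct, the diffusion matrix is smooth and non-negative definite, so it has a locally Lipschitz square root \cite[Section 5.2]{sv}. For distinct $x_1,\dots,x_l$, the operator $\cA^{(l)}$ therefore defines a unique diffusion up to the first collision. Its law is denoted by $\bP_{x_1,\dots,x_l}$. For $l=2$, let $\tau_s$ be the first time at which the two particles are at distance $s\ge0$.

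Finally, fix $y_0\in M$. We encode the map $X^\ve_t(\cdot,y_0)$ by the random probability measure $\Pi^\ve_t$ on $\T^m\times\T^m$ which is the image of Lebesgue measure under $x\mapsto(x,X^\ve_t(x,y_0))$.

\begin{theorem}\label{thm.main}
Assume {\bf (A)} and {\bf (H1)}--{\bf (H4)}, and let $m\ge2$.
\begin{enumerate}
\item[\rm(1)] Let $x_1,\dots,x_l$ be distinct. There is no collision under $\bP_{x_1,\dots,x_l}$. For all $y_1,\dots,y_l$, the law of $(X^\ve(x_i,y_i))_{i\le l}$ on $C([0,\infty),(\T^m)^l)$ converges weakly to $\bP_{x_1,\dots,x_l}$ as $\ve\searrow0$.
\item[\rm(2)] For every $t>0$, $\Pi^\ve_t$ converges in law to a random measure $dx\,K_t(x,dx')$.
\item[\rm(3)] If $\Lambda_x(2)\le0$ for all $x$, then a.s.\ $K_t(x,\cdot)$ is a Dirac mass for almost every $x$. If $\Lambda_x(2)<0$ for all $x$, the laws in {\rm(1)} are the finite-point motions of a Kunita flow of homeomorphisms.
\item[\rm(4)] Almost surely, $K_t(x,\cdot)$ has no atom for almost every $x$ in the open set $\{x\mid\Lambda_x(2)>0\}=\{x\mid\xi(x)<2\}$. For every $x$ in this set and every $\gamma>0$,
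\begin{equation}\label{eq.rich}
\lim_{s\searrow0}\,\liminf_{x'\to x}\,\bP_{x,x'}\bigl(s^{2-\xi(x)+\gamma}\le\tau_s\le s^{2-\xi(x)-\gamma}\bigr)=1.
\end{equation}
\end{enumerate}
In particular, the limit is a random map if and only if $\max_x\Lambda_x(2)\le0$.
\end{theorem}

With a single slow variable the particles coalesce instead, as in the flows of Harris \cite{har}.

\begin{theorem}\label{thm.one}
Assume {\bf (A)} and {\bf (H1)}--{\bf (H4)}. Let $m=1$ and $\min_x\xi(x)\ge1$, which is automatic if $M$ is a circle. For distinct $x_i$, $(X^\ve(x_i,y_i))_{i\le l}$ converges in law to the diffusion generated by $\cA^{(l)}$ in which particles stay together after they meet. If $\Lambda_x(2)>0$, then $\lim_{x'\to x}\bP_{x,x'}(\tau_0\le t)=1$ for every $t>0$.
\end{theorem}

\begin{remark}
The assumptions on the fast motion are generic. Require the two spanning conditions of {\bf (H1)} for all pairs of distinct points of $\cZ$ and all non-zero tangent vectors of $\cZ$. This implies {\bf (H1)}--{\bf (H3)}. By transversality it holds for generic $(V_j)$ when $e\ge4n+2m$.

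There are also explicit examples. Take finitely many fields $E_a$ on $M$ satisfying {\bf (H1)}, any $\alpha\ne0$, and any $V_0$ independent of $x$. Let $V^x_1,\dots,V^x_e$ run through the fields $E_a$, $\alpha\cos(2\pi x^i)E_a$ and $\alpha\sin(2\pi x^i)E_a$. The pair is elliptic for $x\neq x'$. Condition {\bf (H3)} holds because $[E_a,s]=0$ for all $a$ forces $[V^x_j,s]=0$ for all $j$. Here the feedback is arbitrarily weak, and the law of $\phi^x$ does not even depend on $x$.
\end{remark}

\begin{example}
The exponent $\xi$ is often determined by geometry. We use that $\E[|D\phi^x_t(y)v|^p]\asymp e^{t\Lambda_x(p)}$ uniformly in unit vectors (Subsection \ref{subsec.mle}).
\begin{enumerate}
\item[(i)] If $M$ is not simply connected, the length of the image of a non-contractible loop is bounded below. So $\Lambda_x(1)\ge0$ and $\xi\le1$. Thus, for $m\ge2$ and periodic fast variables, the limit is \emph{never} a random map under our assumptions.
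\item[(ii)] If $M=S^n$ and all $V^x_j$ are conformal, then $|D\phi^x_t(y)v|^n$ is the Jacobian, whose integral is constant. So $\xi\equiv n$. This covers every system on the circle. Since a basis of the M\"obius algebra satisfies {\bf (H1)}, all three signs of $\Lambda_x(2)$ occur.
\item[(iii)] If the frozen flows preserve volume, then $\|D\phi^x_t\|\ge1$ and $\xi\equiv0$.
\end{enumerate}
\end{example}

\begin{remark}
The dissipativity condition (H6) of \cite{ina3}, which concerns a fast variable in $\R^n$, is a pointwise condition implying $\Lambda_x(2)<0$. Theorem \ref{thm.main} shows that, for flows, mean square stability is more than a convenience. We do not treat non-compact state spaces. For $m=1$ and $\min\xi<1$ we identify the limit only up to the first collision.
\end{remark}

From now on {\bf (A)} and {\bf (H1)}--{\bf (H4)} are in force.

\section{Two-point motion of the frozen flows}\label{sec.frozen}

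\subsection{Moment Lyapunov exponents}\label{subsec.mle}

The derivative flow on $TM$ is generated by the complete lifts $\tilde V_j$ of $V^x_j$. Its generator $\tilde\cL=\tilde V_0+\frac12\sum_{j\geq 1}\tilde V_j^2$ commutes with dilations and is elliptic off the zero section by {\bf (H1)}. For $\zeta\in\mathbb C$ define an elliptic operator $\cL_\zeta$ on $PM$ by $\tilde\cL(|v|^\zeta\varphi)=|v|^\zeta\cL_\zeta\varphi$. For real $p$, the Krein--Rutman theorem gives an algebraically simple principal eigenvalue with positive eigenfunctions for $\cL_p$ and its adjoint. They are analytic in $p$ and smooth in $x$. We obtain $U_p\asymp|v|^p$, homogeneous of degree $p$, with
\[
\tilde\cL U_p=\Lambda_x(p)U_p .
\]
Since $\E[U_p(D\phi^x_tv)]=e^{t\Lambda_x(p)}U_p(v)$, this eigenvalue is the limit in \eqref{def.Lambda}. Clearly $\Lambda_x(0)=0$.

\begin{lemma}\label{lem.convex}
There is $c>0$ such that $\Lambda_x''(p)\ge2c$ for all $x$ and $p$. Consequently $\xi$ is finite and continuous, and
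\begin{equation}\label{eq.sign}
\Lambda_x(p)\le-cp(\xi(x)-p)\ \ (0\le p\le\xi(x)),\qquad
\Lambda_x(p)\ge cp(p-\xi(x))\ \ (p\ge\xi(x)).
\end{equation}
\end{lemma}

\begin{proof}
The operator $\cL^{(p)}F=U_p^{-1}(\tilde\cL-\Lambda_x(p))(U_pF)$ is a diffusion generator with the same principal part as $\tilde\cL$. Put $F=\partial_p\log U_p$. Differentiating the eigenvalue equation once and twice in $p$ gives
\[
\Lambda_x'(p)=\cL^{(p)}F,\qquad \Lambda_x''(p)=\sum_{j\ge1}(\tilde V_jF)^2+\cL^{(p)}\partial_pF .
\]
The function $\partial_pF$ lives on $PM$, and at its minimum the last term is non-negative. The generator of dilations maps $F$ to $1$. By {\bf (H1)} it is a combination of the $\tilde V_j$, $j\geq1$, with bounded coefficients. This proves the first claim. Hence $\Lambda_x(p)/p$ has derivative at least $c$, which gives the rest.
\end{proof}

\subsection{Moments of the distance}

Let $r\colon M^2\to[0,1]$ be symmetric, smooth and positive off $\Delta$, and equal to the Riemannian distance near $\Delta$. We identify a neighbourhood of $\Delta$ with one of the zero section through $(y,v)\mapsto(\exp_y(-v/2),\exp_y(v/2))$. Then $r=|v|$, and $U_p$ becomes a function near $\Delta$. Polar coordinates in $v$ compactify $M^2\setminus\Delta$ to a manifold with boundary $\{r=0\}$. Smooth vector fields tangent to this boundary are called b-fields. Near the boundary they are spanned by $r\partial_r$ and the fields on the unit sphere bundle. We write $u=O_b(r^q)$ if $u$ and its first two derivatives along b-fields are $O(r^q)$.

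Let $\cL^{x,x'}$ be the generator of the pair, and $\cL^x=\cL^{x,x}$. The field $V^{x,x}_j$ is tangent to $\Delta$. It is therefore a b-field, equal to $\tilde V_j$ up to $r$ times a b-field. Condition {\bf (H1)} says that the $V^{x,x}_j$, $j\ge1$, span the b-fields. The difference $V^{x,x'}_j-V^{x,x}_j$ is $\delta/r$ times a b-field which is bounded with its derivatives. Thus, for $u=O_b(r^q)$,
\begin{equation}\label{eq.err}
|(\cL^x-\tilde\cL)u|\le Cr^{q+1}\ \text{ near }\Delta,\qquad
|(\cL^{x,x'}-\cL^x)u|\le C\delta r^{q-1}\ \text{ on }\{r\ge\delta\}.
\end{equation}
For $x\ne x'$ we use the abbreviations
\[
\mu=\mu^{x,x'},\qquad\xi=\xi(x),\qquad\rho=r+\delta,\qquad\kappa=\kappa(x,x')=\mu(r^2).
\]
Let $u=O_b(r^q)$ with $q\ge0$. Multiply $u$ by a smooth function of $r/\delta$ which is $0$ for $r\le\delta$ and $1$ for $r\ge2\delta$. Then apply $\cL^{x,x'}$ and integrate. By the invariance of $\mu$ and \eqref{eq.err},
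\begin{equation}\label{eq.basic}
|\mu(\cL^xu)|\le C\delta\,\mu(\rho^{q-1}).
\end{equation}

\begin{lemma}\label{lem.upper}
Fix $q_0\in(0,1]$ and $\vartheta\in(0,1/2]$. Uniformly in $x\ne x'$ and $q\in[q_0,\xi(x)]$,
\begin{equation}\label{eq.upper}
(\xi-q)\,\mu(\rho^q)+\mu(\rho^{\xi+\vartheta})\le C\delta^q.
\end{equation}
If $\min\xi>0$, then $\E[r(\phi^x_t(y),\phi^x_t(y'))]\le Ce^{-ct}$ uniformly in $x,y,y'$.
\end{lemma}

\begin{proof}
Let $q\in[q_0/2,\xi]$ and $g=(\xi-q)r^q+r^{\xi+\vartheta}$. We first construct $G$ on $M^2\setminus\Delta$ such that, uniformly in $x$ and $q$,
\begin{equation}\label{eq.G}
G\asymp r^q,\qquad G=O_b(r^q),\qquad\cL^xG\le-cg.
\end{equation}
Put $G_0=U_q-U_{\xi+\vartheta}$. By \eqref{eq.sign} and \eqref{eq.err}, $\cL^xG_0\le-cg+Cr^{q+1}$. Distinguishing whether $\xi-q\ge1/4$ or not, we get $r^{q+1}\le4r^{1/4}g$. So $G_0$ satisfies \eqref{eq.G} on $\{r\le r_0\}$ for a small $r_0$.

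Choose $a>0$ with $G_0\ge3a$ on $\{r_0/2\le r\le r_0\}$, and $r_1>0$ with $G_0\le a$ on $\{r\le2r_1\}$. Let $\Phi$ be smooth, concave and non-decreasing, equal to the identity on $[0,a]$ and constant on $[2a,\infty)$. Then $\Phi(G_0)$ extends by a constant to $\{r\ge r_0\}$. The function $\cL^x\Phi(G_0)$ is non-positive everywhere and at most $-cg$ on $\{r\le2r_1\}$. Next solve the elliptic Dirichlet problem $\cL^xG_1=-1$ on $\{r>r_1\}$ with zero boundary values, and cut $G_1\geq0$ off between $r_1$ and $2r_1$. For small $c_1>0$, $G=\Phi(G_0)+c_1G_1$ satisfies \eqref{eq.G}.

By \eqref{eq.basic} and \eqref{eq.G},
\begin{equation}\label{eq.up2}
(\xi-q)\,\mu(\rho^q)+\mu(\rho^{\xi+\vartheta})\le C\delta^q+C\delta\,\mu(\rho^{q-1}).
\end{equation}
Now let $q\ge q_0$ and $q'=q-q_0/2$. For every $\alpha>0$ we have $\delta\rho^{q'-1}\le\alpha\rho^{q'}+C_\alpha\delta^{q'}$. Since $\xi-q'\ge q_0/2$, \eqref{eq.up2} for $q'$ gives $\mu(\rho^{q'})\le C\delta^{q'}$. As $\delta\rho^{q-1}\le\delta^{q-q'}\rho^{q'}$, \eqref{eq.up2} for $q$ then gives \eqref{eq.upper}.

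For the last claim take $q=\min\{1,\frac12\min\xi\}$. Then $\cL^xG\le-cG$ and $r\le CG$. Distinct points never meet under $\phi^x$, so It\^o's formula applies.
\end{proof}

The next lemma is the only place where {\bf (H3)} is used.

\begin{lemma}\label{lem.feedback}
For every $A>0$ there is $c>0$ such that $\mu(r\ge A\delta)\ge c$ whenever $\delta$ is small enough.
\end{lemma}

\begin{proof}
Otherwise $\mu(r\ge A\delta)\to0$ along a sequence $(x_k,x_k')\to(x,x)$, and we may assume $(x_k'-x_k)/\delta_k\to\ell$. A subsequence of the laws of $(y,\delta_k^{-1}\exp_y^{-1}y')$ converges to a probability measure on $\{|v|\le A\}\subset TM$. Since $\phi^x_t(y)$ is smooth in $(x,y)$, this measure is invariant under the flow
\[
(y,v)\mapsto\bigl(\phi^x_t(y),\,D\phi^x_t(y)v+\partial_\ell\phi^x_t(y)\bigr).
\]
In local coordinates this flow is generated by $\hat V_j=(V^x_j,\,DV^x_j\,v+\partial_\ell V^x_j)$. Let $\cS$ be the compact support of the measure. By the Stroock--Varadhan support theorem, $\cS$ is invariant under the forward flow of $\hat V_0+\sum_{j\geq1}c_j\hat V_j$ for all constants $c_j$. Letting $c_j\to\pm\infty$, it is also invariant under the flows of $\pm\hat V_j$, $j\ge1$. In particular it projects onto $M$.

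If $(y,v)$ and $(y,v')$ lie in $\cS$, the orbit of $(y,v-v')$ under the flows of $\pm\tilde V_j$, $j\ge1$, is bounded. By {\bf (H1)} the orbit of a non-zero vector is a connected component of $TM\setminus0$. Hence $v=v'$, and $\cS$ is the graph of a vector field $s$. This graph is locally parametrized by composing the flows of $n$ fields $\hat V_j$ with linearly independent projections, so $s$ is smooth. Each $\hat V_j$, $0\le j\le e$, is tangent to it. That means $\partial_\ell V^x_j=[V^x_j,s]$, contrary to {\bf (H3)}.
\end{proof}

\begin{lemma}\label{lem.lower}
Fix $q_0,\vartheta\in(0,1]$. For small $\delta$, uniformly in $x$,
\[
\mu(\rho^{\xi+\vartheta})\le C\kappa,\qquad\text{and}\qquad\delta^{\xi}\le C\kappa\quad\text{if }\xi\ge q_0 .
\]
\end{lemma}

\begin{proof}
For the first bound take $p=\xi+\vartheta$, $U=U_p$ and $g=r^p$. For the second take $p=\xi$, $\gamma=q_0/2$, $U=U_\xi+U_{\xi+1/2}-\delta^\gamma U_{\xi-\gamma}$ and $g=\delta^\xi$. By \eqref{eq.sign} and \eqref{eq.err}, for $r\ge\delta$ near $\Delta$, the function $\cL^{x,x'}U$ is bounded below by
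\[
r^p\{c-C(r+\delta/r)\}\qquad\text{and}\qquad r^p\{cr^{1/2}+c(\delta/r)^\gamma-C(r+\delta/r)\},
\]
respectively. So for large $A$ and small $r_0$, in both cases
\[
U\asymp r^p\quad\text{and}\quad\cL^{x,x'}U\ge cg\qquad\text{on }\{A\delta\le r\le r_0\}.
\]
There are $A'$, independent of $\delta$, and a smooth convex non-decreasing $\Phi$ such that $\Phi(U)=0$ for $A\delta\le r\le2A\delta$ and $\Phi'(U)=1$ for $A'\delta\le r\le r_0$. Extend $\Phi(U)$ by zero to $\{r\le A\delta\}$, and cut it off between $r_0/2$ and $r_0$. The invariance of $\mu$ and $\cL^{x,x'}\Phi(U)\ge\Phi'(U)\cL^{x,x'}U$ give
\[
\mu(g\,\mathbf 1_{\{r\ge A'\delta\}})\le C\mu(r\ge r_0/2)\le C\kappa .
\]
By Lemma \ref{lem.feedback} the left side is at least $c\delta^p$. Both bounds follow.
\end{proof}

\subsection{A Poisson equation on the blow-up}

We now show that, when $\xi\le 2$, the integral of a function vanishing on $\Delta$ is to leading order a fixed multiple of $\kappa$.

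The swap $(y,y')\mapsto(y',y)$ acts freely on the compactification of $M^2\setminus\Delta$. The quotient is a compact connected manifold with boundary $PM$. Give its interior a metric with cylindrical end $(dr/r)^2+g_{PM}$, and let $\cH^k$ be the $L^2$-Sobolev space of order $k$. We fix $k$ so large that $u\in r^p\cH^k$ implies $u=O_b(r^p)$. By {\bf (H1)}, $\cL^x$ is elliptic in this geometry and asymptotic on the end to $\tilde\cL$.

We use the theorem of Lockhart and McOwen \cite{lm} (see also \cite[Theorems 5.60 and 6.5]{mel}) in the following form. For $t\in\R$, call $\zeta$ a root of $\cL^x-t$ if $\cL_\zeta-t$ is not invertible. Each vertical strip of finite width contains finitely many roots. If no root has real part $p$, then $\cL^x-t\colon r^p\cH^{k+2}\to r^p\cH^k$ is Fredholm. When $p$ increases, the index drops by the total multiplicity of the roots crossed. A root has multiplicity one if $(\cL_\zeta-t)^{-1}$ has a simple pole of rank one there.

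\begin{lemma}\label{lem.index}
Fix $x$. If $p>\xi$ is close enough to $\xi$, then $\cL^x\colon r^p\cH^{k+2}\to r^p\cH^k$ is Fredholm of index $-1$.
\end{lemma}

\begin{proof}
Representing the semigroups through the derivative flow, we have $|e^{s\cL_\zeta}\varphi|\le e^{s\cL_{\operatorname{Re}\zeta}}|\varphi|$. So the eigenvalues of $\cL_\zeta$ have real part at most $\Lambda_x(\operatorname{Re}\zeta)$. Hence $\cL^x-t$ is Fredholm at the weight $\xi$ for every $t>0$. It is invertible for large $t$ by G{\aa}rding's inequality, so its index is $0$ for all $t>0$.

Suppose that $\cL_{\xi+i\tau}\varphi=0$ with $\varphi\ne0$, and put $F=|v|^{\xi+i\tau}\varphi/U_\xi$. In the notation of Lemma \ref{lem.convex}, $\cL^{(\xi)}F=0$ and $\cL^{(\xi)}|F|^2=\sum_{j\ge1}|\tilde V_jF|^2$. As $|F|^2$ is a function on $PM$, the maximum principle gives $\tilde V_jF=0$ for $j\ge1$. So $F$ is locally constant and $\tau=0$. Therefore, if $p$ is close to $\xi$, the only root of $\cL^x$ in the strip $\xi\le\operatorname{Re}\zeta\le p$ is $\xi$.

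For $t\in[0,1]$ the roots of $\cL^x-t$ in this strip are bounded, again by G{\aa}rding's inequality. They therefore tend to $\xi$ as $t\searrow0$. For small $t$ they are solutions of $\Lambda_x(\zeta)=t$, where the simple eigenvalue $\Lambda_x$ is continued analytically near $\xi$. We have $\Lambda_x(\xi)=0$, $\Lambda_x'(\xi)\ge0$ and $\Lambda_x''(\xi)>0$. So there are one or two solutions near $\xi$, all real, and exactly one of them exceeds $\xi$. It has multiplicity one, because $\Lambda_x'>0$ there. Thus $\cL^x-t$ has index $-1$ at the weight $p$. Let $t\searrow0$.
\end{proof}

\begin{proposition}\label{prop.poisson}
Let $\xi(x_0)\le2$. There are a neighbourhood $O$ of $x_0$ and $\gamma>0$ with the following property. Let $\Gamma^x(y,y')$ be smooth in $(x,y,y')$, symmetric in $(y,y')$ and zero on $\Delta$. Then there is a number $\nu^x(\Gamma)$, linear in $\Gamma$ and smooth in $x\in O$, such that
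\[
|\mu(\Gamma^x)-\nu^x(\Gamma)\kappa|+\delta\mu(\rho)\le C(\delta^\gamma\kappa+\delta^2),\qquad x\ne x'\in O .
\]
If $\Gamma^{x_0}\ge0$ and $\Gamma^{x_0}$ is not $o(r^2)$, then $\nu^{x_0}(\Gamma)>0$.
\end{proposition}

\begin{proof}
Take $p$ as in Lemma \ref{lem.index} for $x_0$. If $\xi(x_0)<2$, let $p<2$ and $\cE^k=r^p\cH^k$. If $\xi(x_0)=2$, let $p<3$ and
\[
\cE^k=\chi r^2H^k(PM)\oplus r^p\cH^k,
\]
where $\chi(r)$ is a cut-off equal to one near $\Delta$. In both cases $\cL^x\colon\cE^{k+2}\to\cE^k$ is bounded and smooth in $x$, and has index $-1$ at $x_0$. Indeed, in the second case it is triangular, and its additional diagonal entry $\cL_2$ has index $0$. Since $\Gamma^x$ is even in $v$, it belongs to $\cE^k$. We claim that
\begin{equation}\label{eq.hopf}
u\in\cE^{k+2},\quad\cL^{x_0}u\ge0\qquad\Longrightarrow\qquad\cL^{x_0}u=o(r^2).
\end{equation}

Let $\xi(x_0)<2$. Since $u\to0$ at $\Delta$, the strong maximum principle gives $u\equiv0$ or $u<0$. Suppose $u<0$ and choose $q\in(\xi(x_0),p)$. Then $\cL^{x_0}U_q\ge0$ on $\{r\le r_0\}$ for a small $r_0$. By the maximum principle, $u+cU_q\le0$ there for a small $c>0$. This contradicts $u=O(r^p)$. So $u\equiv0$.

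Let $\xi(x_0)=2$, and let $\chi r^2\varphi$ be the first component of $u$. Then $\cL^{x_0}u=r^2\cL_2\varphi+O(r^p)$, so $\cL_2\varphi\ge0$. Since $\Lambda_{x_0}(2)=0$, the adjoint of $\cL_2$ annihilates a positive function. Hence $\cL_2\varphi=0$. This proves \eqref{eq.hopf}.

The operator $\cT_x(u,\nu)=\cL^xu+\nu r^2$ from $\cE^{k+2}\oplus\R$ to $\cE^k$ has index $0$ at $x_0$. If $\cT_{x_0}(u,\nu)=0$, then \eqref{eq.hopf} for $u$ or $-u$ gives $\nu=0$, and the maximum principle gives $u=0$. So $\cT_x$ is invertible near $x_0$, with inverse smooth in $x$. Define $(u,\nu^x(\Gamma))=\cT_x^{-1}\Gamma^x$. If $\Gamma^{x_0}\ge0$ and $\nu^{x_0}(\Gamma)\le0$, then $\cL^{x_0}u\ge\Gamma^{x_0}\ge0$, and $\Gamma^{x_0}=o(r^2)$ by \eqref{eq.hopf}. This proves the last assertion.

By \eqref{eq.basic}, the quantity to be estimated is at most $C\delta\mu(\rho^{(p\wedge2)-1})$. If $\xi(x_0)=2$, this is $O(\delta^2)$ by Lemma \ref{lem.upper} with $q=1$. If $\xi(x_0)<2$, take $\gamma\in(0,1)$ and $O$ so small that $p-\gamma\ge\xi(x)+\gamma$ on $O$. Then $\delta\mu(\rho^{p-1})\le\delta^\gamma\mu(\rho^{p-\gamma})\le C\delta^\gamma\kappa$ by Lemma \ref{lem.lower}.
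\end{proof}

\section{Slow-fast system of rough differential equations}\label{sec.SF}

Put $\eta=\sqrt\ve$. By self-similarity, $(X^\ve_{\ve t},Y^\ve_{\ve t})$ has the same law, jointly in the initial points, as the solution $Z_t=(X_t,Y_t)$ of
\begin{equation}\label{eq.fast}
dX=\eta^2f(Z)\,dt+\eta\,\sigma(Z)\,dB,\qquad dY=V_0(Z)\,dt+\sum_jV_j(Z)\,dw^j .
\end{equation}
We study \eqref{eq.fast} up to time $T\eta^{-2}$, for a fixed $T$.

\subsection{The time-one map}

We work on the canonical space of $(B,w)$. Let $\theta$ be the shift of increments by one unit of time, and let $\E^w$ and $\E^B$ be the partial expectations. For a random field $G$ without a time index we write $G_k=G\circ\theta^k$. We call a smooth random field on a compact manifold \emph{tame} if each of its $C^j$-norms has moments of all orders. Products and compositions of tame fields are tame. The letter $R$ denotes a random variable with moments of all orders, independent of $\eta$, which may change from line to line.

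Put $\hat\sigma=\bar\sigma$ if $H<1/2$, and $\hat\sigma=0$ otherwise. Let $\psi_t$ be the flow of $d\psi=\eta\hat\sigma(\psi)dB$, and let $\Psi_t=\psi_t^{-1}$. The process $\eta B_{t/\eta^2}$ has the law of $\eta^{1-2H}B_t$. By the continuity of flows and their inverses in the driving RP \cite[Section 11.2]{fv},
\begin{equation}\label{eq.beta}
\beta_\eta:=\max_{k\le T\eta^{-2}+1}\|\Psi_k-\mathrm{id}\|_{C^2}\to0\quad\text{in probability as }\eta\to0.
\end{equation}

\begin{lemma}\label{lem.tame}
As functions of $\eta\in[-1,1]$ and $z=(x,y)$, the fields $(X_1(z)-x,Y_1(z))$ and $\Psi_1(x)-x$ are tame. Moreover $\sup_{t\le1,z}|X_t(z)-x|\le|\eta|R$.
\end{lemma}

\begin{proof}
Embed $M$ in a Euclidean space, regard $\eta$ as a state variable, and extend the coefficients to $C^\infty_{\rm b}$ fields. Since $H>1/4$, there are $p>\max\{2,1/H\}$ and $q<2$ with $1/p+1/q>1$ such that the Cameron--Martin space of $(B,w)$ embeds in the paths of finite $q$-variation. By \cite[Theorem 6.3]{cll}, $[0,1]$ can be cut into $N$ intervals on which $\Xi$ has $p$-variation at most one, where $\mathbb P(N>j)\le C\exp(-cj^{2/q})$. On each interval the flows and their inverses have derivatives of any given order bounded by a constant \cite[Section 11.2]{fv}. By the chain rule, each $C^j$-norm is at most $C_j^{N+1}$, uniformly in $t\le1$. This has all moments, as $2/q>1$. The last claim follows because $X_t=x$ when $\eta=0$.
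\end{proof}

Let $\tilde\sigma=\sigma-\hat\sigma$ and $g_t=\tilde\sigma(x,\phi^x_t(y))$. The $\eta$-derivative of $\Psi_1(X_1(z))$ at $\eta=0$ is the tame field
\begin{equation}\label{eq.S}
S(z)=\int_0^1g_t\,dB_t=g_1B_1-\int_0^1(d^{\rm I}g_t)B_t ,
\end{equation}
where $d^{\rm I}$ denotes It\^o integration. The second equality is integration by parts when $B$ is replaced by a polygonal approximation. It passes to the limit because the corresponding lifts converge to $\Xi$ in probability \cite[Chapter 15]{fv}.

We define a corrector by $u=0$ if $H=1/2$, and otherwise by
\[
u(x,\cdot)=\sum_{j\ge0}P^x_j\,\bar S_j(x,\cdot),\qquad\bar S=\E^w[S].
\]
For $H\ne1/2$, $\tilde\sigma$ is centred under $\mu^x$, and so is $\bar S$ by \eqref{eq.S}. We may thus replace $P^x_j$ by $(P^x_1-\mu^x)^j$. These operators decay exponentially together with their $x$-derivatives, by Leibniz' rule. So $u$ is tame. It depends on $B$ only. Taylor's formula in $\eta$ gives
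\begin{equation}\label{eq.Theta}
\Theta(z):=\Psi_1\bigl(X_1(z)+\eta u_1(Z_1(z))\bigr)-x-\eta u(z)=\eta\,\fm(z)+\eta^2\fb(z)+O(|\eta|^3R)
\end{equation}
with tame fields $\fm$ and $\fb$, where
\[
\fm(z)=S(z)+u_1(x,\phi^x_1(y))-u(z).
\]

If $H\ne1/2$, let $\cG_k$ be generated by the whole path $B$ and by $w|_{[0,k]}$. Then $u=\bar S+P^x_1u_1$ gives $\E^w[\fm]=0$. If $H=1/2$, let $\cG_k$ be generated by $(B,w)|_{[0,k]}$. In both cases
\begin{equation}\label{eq.mart}
\E[\fm_k(z)\mid\cG_k]=0 .
\end{equation}
We have
\[
\int_0^k\sigma(x,\phi^x_t(y))\,dB_t=\sum_{j<k}\fm_j(x,\phi^x_j(y))+\hat\sigma(x)B_k+u(z)-u_k(x,\phi^x_k(y)),
\]
and the last three terms are $o(\sqrt k)$ in $L^2$. So the limit \eqref{def.Q} exists and is given by the first two formulas below. The third formula defines $b$.
\begin{equation}\label{eq.bQ}
\begin{gathered}
Q(x,x')=\int\E[\fm(x,y)\otimes\fm(x',y')]\,\mu^{x,x'}(dy,dy')\qquad(x\ne x'),\\
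Q(x,x)=\int\E[\fm(x,y)^{\otimes2}]\,\mu^x(dy),\qquad b(x)=\int\E[\fb(x,y)]\,\mu^x(dy).
\end{gathered}
\end{equation}
The properties of $Q$ and $b$ stated in Section \ref{sec.main} follow from \eqref{def.Q} and \eqref{eq.bQ}.

\begin{lemma}\label{lem.nondeg}
If $\ell\ne0$ and $y\ne y'$, then $\ell^\top(\fm(x,y)-\fm(x,y'))$ is not a.s.\ zero.
\end{lemma}

\begin{proof}
Consider the Banach space of continuous paths with $B_0=0$ and $B_t=o(t)$ at infinity, normed by $\sup_t|B_t|/(1+t)$. By \eqref{eq.S} and the definition of $u$, the map $B\mapsto\ell^\top(\fm(x,y)-\fm(x,y'))$ is bounded and linear from this space to $L^2(\mathbb P^w)$. If it vanishes a.s., it vanishes on the Cameron--Martin space, and so at every $B\in C^\infty_c((0,1),\R^d)$. For such $B$ we have $u_1=0$.

Put $F(y,y')=\ell^\top(\sigma(x,y)-\sigma(x,y'))$. It follows that $\int_0^1F(\phi^x_t(y),\phi^x_t(y'))\dot B_t\,dt$ is deterministic for all such $B$. Hence $F(\phi^x_t(y),\phi^x_t(y'))$ has deterministic increments on $[0,1]$, and its quadratic variation vanishes. So $V^{x,x}_jF(y,y')=0$ for $j\geq1$, and the same holds along the trajectory. By {\bf (H1)} the law of the trajectory at time one has full support in $M^2\setminus\Delta$, and $dF=0$ there. This contradicts {\bf (H4)}.
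\end{proof}

\subsection{The limiting martingale problem}

Call a compact set $\cK\subset\T^m\times\T^m$ \emph{admissible} if $\mu^{x,x'}$ is defined and weakly continuous on $\cK$, and
\begin{equation}\label{eq.mix}
\|P^{x,x'}_jg-\mu^{x,x'}(g)\|_\infty\le Ce^{-cj}\|g\|_{C^1},\qquad(x,x')\in\cK .
\end{equation}
Every compact set which misses the diagonal is admissible. If $\min\xi>0$, the last claim of Lemma \ref{lem.upper} bounds the oscillation of $P^{x,x'}_jg$ by $Ce^{-cj}\|g\|_{C^1}$ for all $(x,x')$. Then $\T^m\times\T^m$ is admissible, $\mu^{x,x}$ is the copy of $\mu^x$ on $\Delta$, and $Q$ is continuous everywhere.

\begin{lemma}\label{lem.lln}
Let $Z^1,\dots,Z^l$ solve \eqref{eq.fast}, and write $\mathbf X=(X^1,\dots,X^l)$. Let $\cK$ be admissible, and let $\chi\in C((\T^m)^l)$ vanish unless $(x_1,x_2)\in\cK$. Let $G$ be a tame field on $\cZ^2$ which depends only on $B$ and $w|_{[0,1]}$. Put $\bar G(x,x')=\mu^{x,x'}(\E[G(x,\cdot,x',\cdot)])$. Then, for $t\le T$,
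\[
\eta^2\sum_{k<t\eta^{-2}}\chi(\mathbf X_k)\bigl\{G_k(Z^1_k,Z^2_k)-\bar G(X^1_k,X^2_k)\bigr\}\to0\quad\text{in }L^1 .
\]
The same holds for a field of one particle, with $\mu^x$ and any continuous $\chi$.
\end{lemma}

\begin{proof}
Let $\mathbf z_j=(x,\phi^x_j(y),x',\phi^{x'}_j(y'))$. We first show that
\[
a_N:=\E^B\Bigl[\sup_{(x,x')\in\cK,\ y,y'}\E^w\Bigl|\frac1N\sum_{j<N}G_j(\mathbf z_j)-\bar G(x,x')\Bigr|\Bigr]\to0\qquad(N\to\infty).
\]
Put $G'=\E^w[G]$ and $G''(x,x')=\mu^{x,x'}(G'(x,\cdot,x',\cdot))$. Given $B$, the terms $(G-G')_j(\mathbf z_j)$ are martingale differences. Their average has $\E^w$-second moment at most $N^{-2}\sum_j\E^w\|G_j\|_\infty^2$. By the Markov property and \eqref{eq.mix}, the average of $(G'-G'')_j(\mathbf z_j)$ has $\E^w$-second moment at most
\[
CN^{-2}\sum_{i\le j<N}e^{-c(j-i)}\|G'_i\|_{C^1}\|G'_j\|_{C^1}.
\]
Both bounds are independent of the initial point and have expectation $O(1/N)$. Finally, the average of the $G''_j$ tends to $\bar G$ in $L^1(\mathbb P^B;C(\cK))$, by the mean ergodic theorem for the increments of $B$. So $a_N\to0$.

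Now cut the sum into blocks $[k,k+N)$ with $N$ fixed. By Lemma \ref{lem.tame}, within a block each $Z^i_{k+j}$ is within $\eta R_k$ of the frozen trajectory started from $Z^i_k$, where $R$ depends on $N$. Replacing it by that trajectory causes a total error which tends to zero in $L^1$. Given $B$ and $w|_{[0,k]}$, the later increments of $w$ are Brownian. So the upper limit of the $L^1$-norm is at most $T\|\chi\|_\infty a_N$. Let $N\to\infty$. The proof for one particle is identical.
\end{proof}

\begin{proposition}\label{prop.mp}
The laws of $(X^\ve(x_i,y_i))_{i\le l}$ are tight as $\ve\searrow0$. Every limit point solves the martingale problem for $\cA^{(l)}$ with smooth test functions compactly supported where the particles are distinct. If $\min\xi>0$, it does so with all smooth test functions.
\end{proposition}

\begin{proof}
We work on the event $\{\beta_\eta\le1\}\in\cG_0$, whose probability tends to one. For each particle put
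\[
\tilde X_k=X_k+\eta u_k(Z_k),\qquad\hat X_k=\Psi_k(\tilde X_k),\qquad J_k=\nabla\Psi_k(\tilde X_k).
\]
These are $\cG_k$-measurable, and
\begin{equation}\label{eq.close}
\sup_{t\in[k,k+1]}|X_t-\hat X_k|+|J_k-\mathrm{Id}|\le C\beta_\eta+\eta R_k .
\end{equation}
By the flow property, $\hat X_{k+1}=\Psi_k(\tilde X_k+\Theta_k(Z_k))$. So \eqref{eq.Theta} gives
\[
\hat X_{k+1}-\hat X_k=\eta J_k\fm_k(Z_k)+\eta^2\fb_k(Z_k)+O\bigl((\eta+\beta_\eta)\eta^2R_k\bigr).
\]
The first term is a martingale difference by \eqref{eq.mart}. By Burkholder's inequality, the fourth moment of $\hat X_{k'}-\hat X_k$ on our event is at most $C(\eta^2|k'-k|)^2$. The maximum of the right side of \eqref{eq.close} over $k\le T\eta^{-2}$ tends to zero in probability. Tightness follows from Kolmogorov's criterion.

For a test function $F$, Taylor's formula and \eqref{eq.close} show that $F(\hat{\mathbf X}_{k+1})-F(\hat{\mathbf X}_k)$ is a martingale difference plus
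\[
\eta^2\sum_i\nabla_iF(\mathbf X_k)\langle\fb_k(Z^i_k)\rangle
+\frac{\eta^2}2\sum_{i,j}\nabla_i\nabla_jF(\mathbf X_k)\langle\fm_k(Z^i_k)\otimes\fm_k(Z^j_k)\rangle
+O\bigl((\eta+\beta_\eta)\eta^2R_k\bigr).
\]
The sum of the error terms tends to zero in $L^1$ by \eqref{eq.beta}. By Lemma \ref{lem.lln} and \eqref{eq.bQ}, the other terms can be replaced in the sum by $\eta^2\cA^{(l)}F(\mathbf X_k)$. Thus
\[
F(\mathbf X_{t/\eta^2})-\int_0^t\cA^{(l)}F(\mathbf X_{s/\eta^2})\,ds
\]
is a martingale up to an error which tends to zero in $L^1$ for each $t$. Since $\cA^{(l)}F$ is bounded and continuous, the claim follows.
\end{proof}

\section{The limiting flow}\label{sec.limit}

\subsection{Relative diffusivity}

The difference of two limiting particles has the diffusion matrix
\[
D(x,x')=Q(x,x)+Q(x',x')-Q(x,x')-Q(x',x)=\mu\bigl(\E[(\fm(x,y)-\fm(x',y'))^{\otimes2}]\bigr).
\]
Since $\fm$ is tame,
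\begin{equation}\label{eq.Dbound}
|D(x,x')|\le C\mu(\rho^2).
\end{equation}

\begin{proposition}\label{prop.D}
For every $x_0$ there are a neighbourhood $O$, a number $\gamma_0>0$ and a smooth field $\Sigma$ of positive definite matrices on $O$ such that
\begin{equation}\label{eq.D}
D(x,x')=\kappa(x,x')\,\Sigma(x)+O(\delta^{\gamma_0}\kappa+\delta^2),\qquad x\ne x'\in O.
\end{equation}
If $0<\xi(x_0)<2$, then $D(x,x')\asymp|x-x'|^{\xi(x)}\,\mathrm{Id}$ for $x,x'$ near $x_0$.
\end{proposition}

\begin{proof}
If $\xi(x_0)>2$, then $D$ and $\kappa$ are $O(\delta^2)$ by \eqref{eq.Dbound} and Lemma \ref{lem.upper}. We take $\Sigma=\mathrm{Id}$.

Let $\xi(x_0)\le2$, and put $\Gamma^x(y,y')=\E[(\fm(x,y)-\fm(x,y'))^{\otimes2}]$. Then $D=\mu(\Gamma^x)+O(\delta\mu(\rho))$. Proposition \ref{prop.poisson}, applied to each entry, gives \eqref{eq.D} with $\Sigma(x)=\nu^x(\Gamma)$. If $\ell^\top\Gamma^{x_0}\ell=o(r^2)$, then $\E[|\nabla_y\ell^\top\fm(x_0,y)|^2]=0$ for all $y$. Lemma \ref{lem.nondeg} then forces $\ell=0$. So $\Sigma$ is positive definite at $x_0$, and hence nearby.

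If $0<\xi(x_0)<2$, Lemma \ref{lem.upper} with $q=\xi(x)$ and small $\vartheta$, together with Lemma \ref{lem.lower}, gives $\kappa\asymp\delta^{\xi(x)}$. The last claim follows from \eqref{eq.D}.
\end{proof}

Write $\cA=\cA^{(2)}$. For $x\neq x'\in O$ put
\[
z=x'-x,\qquad h=\tfrac12\log\langle z,\Sigma(x)^{-1}z\rangle=\log\delta+O(1),\qquad\lambda=\kappa e^{-2h}.
\]
In the coordinates $(x,z)$, the drift of $z$ is $O(\delta)$. The diffusion matrix has diagonal blocks $Q(x,x)$ and $D$. Being non-negative definite, it has off-diagonal block $O(|D|^{1/2})=O(\delta(1+\sqrt\lambda))$. Also $\nabla_x^i\nabla_z^jh=O(\delta^{-j})$ for $1\le i+j\le2$, and
\[
\operatorname{Trace}(\Sigma\nabla_z^2h)=(m-2)e^{-2h},\qquad\langle\nabla_zh,\Sigma\nabla_zh\rangle=e^{-2h}.
\]
With $[h]=\cA(h^2)-2h\cA h$, we obtain from \eqref{eq.D}
\begin{equation}\label{eq.bessel}
\cA h=\frac{m-2}2\lambda+O(1+\sqrt\lambda+\delta^{\gamma_0}\lambda),\qquad
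[h]=\lambda+O(1+\sqrt\lambda+\delta^{\gamma_0}\lambda).
\end{equation}
So $e^h$ is close to a time-changed Bessel process of dimension $m$.

Suppose that $\xi(x_0)<2$ and $0<q<2-\xi(x_0)$. By Lemma \ref{lem.lower}, $\lambda\ge c\delta^{-q}$ if $O$ is small. Then \eqref{eq.bessel} gives, uniformly as $\delta\to0$,
\begin{equation}\label{eq.power}
\cA e^{qh}=\frac q2\,\lambda e^{qh}\,(m-2+q+o(1)),\qquad\lambda e^{qh}\ge c .
\end{equation}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm.main}]
(1) Each pair of particles is an $\cA$-diffusion, so it suffices to exclude collisions for $l=2$. Since $m\ge2$, \eqref{eq.bessel} shows that, for small $O$,
\[
\cA\log(-h)=\frac{\cA h}{h}-\frac{[h]}{2h^2}
\le\frac{C(1+\sqrt\lambda+\delta^{\gamma_0}\lambda)}{|h|}-\frac\lambda{2h^2}
\le C+\frac{C\sqrt\lambda}{|h|}-\frac\lambda{4h^2}\le C .
\]
So $\log(-h)-Ct$ is a local supermartingale while both particles are in $O$. It is bounded below on bounded time intervals, and therefore cannot tend to $+\infty$ in finite time. Finitely many such sets $O$ cover $\T^m$. As the coefficients are bounded, both particles would converge to one point at a finite collision time. They would then stay in one of these sets from some rational time until the collision. Hence collisions have probability zero. By Proposition \ref{prop.mp}, every limit point equals $\bP_{x_1,\dots,x_l}$.

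(2) For continuous $\varphi_1,\dots,\varphi_l$, part (1) and dominated convergence give
\[
\E\Bigl[\prod_{i}\Pi^\ve_t(\varphi_i)\Bigr]\to\int\bE_{x_1,\dots,x_l}\Bigl[\prod_i\varphi_i(x_i,X^i_t)\Bigr]dx_1\cdots dx_l .
\]
The space of probability measures on $\T^m\times\T^m$ is compact, so convergence in law follows from the Stone--Weierstrass theorem. The first marginal of the limit is Lebesgue measure, and disintegration gives $K_t$.

The case $l=2$ shows that $\E[K_t(x,\cdot)\otimes K_t(x',\cdot)]$ is the law of the pair at time $t$ under $\bP_{x,x'}$, for almost every $(x,x')$. Translations are continuous in $L^1$. Hence, for a Borel set $A\subset\T^m$ and continuous $\varphi$ on $\T^m\times\T^m$,
\begin{equation}\label{eq.diag}
\E\int_AK_t(x,\cdot)^{\otimes2}(\varphi)\,dx=\lim_{s\searrow0}\int_A\frac{1}{|\{|z|<s\}|}\int_{|z|<s}\bE_{x,x+z}[\varphi(X^1_t,X^2_t)]\,dz\,dx .
\end{equation}
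This is seen first for product functions $\varphi$ and then by uniform approximation.

(3) Suppose that $\xi\ge2$ everywhere. By \eqref{eq.Dbound} and Lemma \ref{lem.upper} with $q=2-1/\log(1/\delta)$, we have $|D|\le C\delta^2\log(1/\delta)$ for small $\delta$. The function $\varphi=m^{-1}\sum_i\sin^2(\pi z^i)\asymp\delta^2$ therefore satisfies $\cA\varphi\le C\varphi(1-\log\varphi)$. By Jensen's inequality and Osgood's lemma, $\bE_{x,x'}[\varphi(X^1_t,X^2_t)]\to0$ uniformly as $\delta\to0$. By \eqref{eq.diag}, $K_t(x,\cdot)^{\otimes2}$ is carried by the diagonal, so $K_t(x,\cdot)$ is a Dirac mass.

If $\xi>2$ everywhere, then $|D|\le C\delta^2$. This is the Lipschitz condition on the local characteristic $Q$, and $b$ is smooth. So there is a Brownian flow of homeomorphisms with characteristics $(Q,b)$ \cite[Sections 4.2 and 4.5]{kun}. Its $l$-point motion has generator $\cA^{(l)}$.

(4) Let $\xi(x)<2$. We may assume $\gamma<2-\xi(x)$. Let $\tau$ be the exit time of the first particle from a small ball around $x$. It is positive, and its law does not depend on $x'$. Let $|x-x'|<s$ with $s$ small.

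Choose $q\in(2-\xi(x)-\gamma,\,2-\xi(x))$. By \eqref{eq.power}, $\cA e^{qh}\ge c$ up to time $\tau_s\wedge\tau$. So $\bE_{x,x'}[\tau_s\wedge\tau]\le Cs^q$, and
\[
\bP_{x,x'}(\tau_s>t)\le Cs^q/t+\bP_x(\tau\le t).
\]
Next let $p=\max\{\xi(x)-\gamma/2,0\}$. By \eqref{eq.Dbound} and Lemma \ref{lem.upper}, $\cA\delta^2\le C\delta^p$ near $(x,x)$. Hence
\[
\bP_{x,x'}(\tau_s\le t)\le s^{-2}(|x-x'|^2+Cs^pt)+\bP_x(\tau\le t).
\]
Taking $t=s^{2-\xi(x)-\gamma}$ in the first bound and $t=s^{2-\xi(x)+\gamma}$ in the second proves \eqref{eq.rich}.

Now fix $t>0$. By the strong Markov property, for $a<s$,
\[
\bP_{x,x'}(|X^1_t-X^2_t|\le a)\le\bP_{x,x'}(\tau_s>t)+\sup_{|x_1-x_2|=s}\bP_{x_1,x_2}\Bigl(\min_{[0,t]}|X^1-X^2|\le a\Bigr).
\]
The last probability is upper semicontinuous in $(x_1,x_2)$, because the event is closed and the law depends continuously on the initial point. By (1) it decreases to zero as $a\searrow0$, and by Dini's theorem so does the supremum. Letting $x'\to x$, then $a\searrow0$, then $s\searrow0$, we get
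\[
\lim_{a\searrow0}\limsup_{x'\to x}\bP_{x,x'}(|X^1_t-X^2_t|\le a)=0 .
\]
Apply \eqref{eq.diag} with $A=\{\xi<2\}$ and $\varphi=(1-\delta/a)_+$, and let $a\searrow0$. By Fatou's lemma and dominated convergence, a.s.\ $K_t(x,\cdot)^{\otimes2}$ gives no mass to the diagonal for almost every $x\in A$. That is, $K_t(x,\cdot)$ has no atom.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.one}]
Apply Lemma \ref{lem.upper} with $q=1$ and $\vartheta=1/2$. Use its first term where $\xi\ge3/2$ and its second term elsewhere. With \eqref{eq.Dbound} this gives $D\le C\delta$.

By Proposition \ref{prop.mp}, every limit point solves the martingale problem for $\cA^{(l)}$ on all of $\T^l$. After two particles meet, their difference $z_t$ is a semimartingale started at $0$, whose drift and quadratic variation have densities at most $C|z_t|$. Its local time at $0$ vanishes \cite[Chapter IX, Lemma 3.3]{ry}. Tanaka's formula and Gronwall's lemma give $z\equiv0$. So particles stay together after they meet. The law is determined up to the first collision. After that time, the conditional law solves the same problem with fewer distinct particles. By induction on $l$ the limit is unique.

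Finally let $\xi(x)<2$, and take $0<q<2-\xi(x)\le1$. Let $\tau$ be as in the previous proof. By \eqref{eq.power} with $m=1$, we have $\cA e^{qh}\le-c$ up to time $\tau_0\wedge\tau_s\wedge\tau$ for a small fixed $s$. Hence
\[
\bE_{x,x'}[\tau_0\wedge\tau_s\wedge\tau]\le C|x-x'|^q,\qquad
\bP_{x,x'}(\tau_s\le\tau_0\wedge\tau)\le C|x-x'|^q/s^q .
\]
Since the law of $\tau>0$ does not depend on $x'$, it follows that $\tau_0\to0$ in probability as $x'\to x$.
\end{proof}

\end{document}
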